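\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\out}{\mathrm{out}}

\title{Nearly Optimal Approximation of the Gromov-Hausdorff Distance for Metric Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that approximates the Gromov-Hausdorff distance between two metric trees with $n$ nodes within a factor of $O(\min\{n/w_n,\sqrt{rn/w_n}\})$. Here $w_n=\log^3 n/(\log\log n)^2$, and $r$ is the ratio of the largest to the smallest edge length. The best previous factor was $O(\min\{n,\sqrt{rn}\})$. We also prove that, for every $r$, the exponent $3$ cannot be increased unless Ring-LWE can be solved much faster than by lattice reduction. Both results hold for the interleaving distance between merge trees as well.
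\end{abstract}

\section{Introduction}

The Gromov-Hausdorff (GH) distance measures the additive distortion needed to put the points of two metric spaces in correspondence. Metric trees are a natural test case for its computation, because isometry of trees is easy to decide. Agarwal, Fox, Nath, Sidiropoulos and Wang~\cite{afnsw} showed that approximating it within a factor below $3$ is NP-hard for trees. They also gave a polynomial-time $O(\min\{n,\sqrt{rn}\})$-approximation, where $n$ is the number of nodes and $r$ is the ratio of the largest to the smallest edge length. They left open where between these bounds the truth lies.

\paragraph{Related work.}
Schmiedl~\cite{schmiedl} proved factor-$3$ hardness for finite metric spaces. Breitung, Gervens and P\"orzgen~\cite{bgp} recently proved additive inapproximability for unweighted graphs.

The algorithm of~\cite{afnsw} works through the interleaving distance between merge trees, due to Morozov, Beketayev and Weber~\cite{mbw}. Farahbakhsh Touli and Wang~\cite{tw} compute the interleaving distance exactly in time exponential in a local degree parameter, and deduce a fixed-parameter $14$-approximation of the GH distance. Munch and Stefanou~\cite{ms} and Gasparovic et al.~\cite{gasparovic} describe the interleaving distance by heights of common ancestors, a description we use throughout. We know of no earlier improvement on the polynomial-time ratio of~\cite{afnsw}.

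\paragraph{Our results.}
Let $w_n=\log^3 n/(\log\log n)^2$. In Section~\ref{sec:alg} we give a deterministic polynomial-time algorithm with ratio
\[
O\bigl(\min\{n/w_n,\ \sqrt{rn/w_n}\}\bigr)
\]
for the interleaving distance, and hence, by Section~\ref{sec:gh}, for the GH distance. For unit edge lengths the ratio is $O(\sqrt n\,\log\log n/\log^{3/2}n)$.

In Section~\ref{sec:hard} we show that $w_n$ cannot be replaced by $\log^{3+\eta}n$, for any fixed $\eta>0$ and any $r$. This lower bound assumes the hardness of Ring-LWE, a stronger assumption than $\mathrm P\ne\mathrm{NP}$. Under it, the best polynomial-time ratio is $n/\log^{3\pm o(1)}n$ in general and $\sqrt n/\log^{3/2\pm o(1)}n$ for unit edge lengths.

Both bounds come from one connection: approximating within $n/w$ amounts to finding a short integer solution of a linear system of size about $w$. The algorithm of~\cite{afnsw} cuts the trees at heights near which there are no nodes. We allow $O(w)$ nodes near the cuts, describe their effect by linear equations, and solve the equations by lattice reduction. Most of the work goes into turning a solution with large or negative entries back into an interleaving.

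\section{Preliminaries}

All logarithms are to base $2$.

\paragraph{Metric trees and the GH distance.}
A \emph{metric tree} is a finite tree with positive edge lengths. It includes the interior points of its edges and carries the path metric. A \emph{correspondence} between two metric spaces is a relation that covers both. Its \emph{distortion} is the supremum of $|d_1(x,x')-d_2(y,y')|$ over related pairs $(x,y)$ and $(x',y')$. The distance $d_{GH}$ is half the infimum of the distortion over all correspondences.

\paragraph{Merge trees and the interleaving distance.}
A \emph{merge tree} is a finite rooted tree with an infinite edge above its root and a height function that increases upward at unit speed. A point is \emph{below} each of its ancestors, itself included. Two points are \emph{comparable} if one is below the other. We write $x\vee y$ for the lowest common ancestor and $\sigma^t(x)$ for the ancestor $t$ higher than $x$.

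Let $M_1,M_2$ be merge trees with heights $f,g$. Continuous maps $\alpha:M_1\to M_2$ and $\beta:M_2\to M_1$ are \emph{$\eps$-compatible} if both raise heights by $\eps$ and both composites equal $\sigma^{2\eps}$. Such maps commute with the shifts $\sigma^t$. The \emph{interleaving distance} $d_I$ is the infimum of the $\eps$ for which they exist.

To \emph{trim} a tree by $\theta$ is to keep only the points that have a descendant $\theta$ lower. We use three facts from~\cite[Lemmas 5.1, 5.5, 5.6]{afnsw}.
\begin{itemize}
\item[(F1)] In polynomial time one can list $O(n^2)$ numbers, one of which is $d_I$.
\item[(F2)] If all edges are longer than $2\eps$, one can decide in polynomial time whether $d_I\le\eps$.
\item[(F3)] Trimming both trees by the same amount does not increase $d_I$.
\end{itemize}
The next two lemmas are variants of the description of $d_I$ in~\cite{ms,gasparovic}.

\begin{lemma}\label{lem:rel}
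Let $\mathcal C\subseteq M_1\times M_2$ satisfy $|f(a\vee a')-g(b\vee b')|\le\eta$ for all $(a,b),(a',b')\in\mathcal C$. Suppose each leaf of either tree has an ancestor at most $\eta$ higher that occurs in $\mathcal C$. Then $d_I\le2\eta$.
\end{lemma}
\begin{proof}
For $p\in M_1$, choose $(a,b)\in\mathcal C$ with $a$ below $\sigma^\eta(p)$, and let $\alpha(p)$ be the ancestor of $b$ at height $f(p)+2\eta$. Any two choices have $f(a\vee a')\le f(p)+\eta$, so they give the same point. A choice for $p$ also serves for its ancestors, so $\alpha$ is continuous. Define $\beta$ symmetrically. The pair used for $p$ can be used for $\alpha(p)$, so $\beta\alpha=\sigma^{4\eta}$. Likewise $\alpha\beta=\sigma^{4\eta}$.
\end{proof}

In particular, trimming by $\theta$ moves a tree by at most $2\theta$.

\begin{lemma}\label{lem:bij}
If $d_I<1$, there are sets $X_k$ of leaves of $M_k$ and a bijection $\pi:X_1\to X_2$ such that $|f(x\vee x')-g(\pi x\vee\pi x')|\le1$ for all $x,x'\in X_1$. Moreover, for every $p\in M_k$, some leaf of $X_k$ is below $\sigma^4(p)$.
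\end{lemma}
\begin{proof}
Let $\alpha,\beta$ be $1$-compatible. Scan the leaves of $M_1$ by increasing height, and put $x$ in $X_1$ unless a leaf already chosen is below $\sigma^2(x)$. Then $\sigma^2(p)$ has a chosen leaf below it for every $p$. For $x\in X_1$, no point below $\sigma^2(x)$ is lower than $x$. Distinct $x,x'\in X_1$ satisfy $f(x\vee x')>\max\{f(x),f(x')\}+2$.

Let $\pi x$ be any leaf below $\alpha(x)$, and let $X_2=\pi(X_1)$. Clearly $g(\pi x\vee\pi x')\le f(x\vee x')+1$. As $\beta(\pi x)$ is below $\sigma^2(x)$, we have $g(\pi x)\ge f(x)-1$. For $x\ne x'$, the same fact gives
\[
f(x\vee x')\le\max\{g(\pi x\vee\pi x')+1,\ f(x)+2,\ f(x')+2\}.
\]
Only the first term can be this large, which proves the remaining inequality and shows that $\pi$ is injective. Finally, for $p\in M_2$ some $x\in X_1$ is below $\sigma^2\beta(p)$, and then $\pi x$ is below $\sigma^4(p)$.
\end{proof}

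\section{Hardness of Approximation}\label{sec:hard}

Let $m$ be a power of two and $\mathcal R_q=\mathbb Z_q[X]/(X^m+1)$. The \emph{Ring-LWE problem}~\cite{lpr} is to distinguish a uniform pair $(a,b)\in\mathcal R_q^2$ from a pair $(a,az+e)$. In the latter, $a$ is uniform and the coefficients of $z$ and $e$ are independent discrete Gaussians of width $m$.

\medskip\noindent\textbf{Hypothesis.} For every fixed $0<\gamma<1/2$ there are moduli $q=2^{\Theta(m^\gamma)}$ for which no classical randomized algorithm solves Ring-LWE, with advantage $1/2$ for all large $m$, in time $q^{O(1)}$.

\medskip
The fastest attacks we know use lattice reduction (see~\cite{mr}) and take time $2^{\Omega(m/\log q)}=2^{\Omega(m^{1-\gamma})}$. The hypothesis excludes only time $2^{O(m^\gamma)}$.

We pass through integer linear systems $Ax=b$. The \emph{size} of a system is the sum of the absolute values of the entries of $A$ and $b$. It is a \emph{yes} instance if it has a solution with entries in $\{-1,0,1\}$. It is \emph{$B$-far} if it has no integer solution with $\|x\|_\infty\le B$.

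\begin{lemma}\label{lem:lwe}
Let $q=2^{\Theta(m^\gamma)}$. From a pair in $\mathcal R_q^2$ one can compute, in time $m^{O(1)}$, a system of size $O(m\log q\log^4m)$. With probability $1-o(1)$, it is a yes instance for a Ring-LWE pair and $q^{1/3}$-far for a uniform pair.
\end{lemma}
\begin{proof}
We first switch the modulus, as in~\cite{bv}. Let $q'$ be the largest product of initial odd primes that is at most $q$. These primes are $O(\log q)$, and $q'\ge q/m$. Round $(q'/q)a$ and $(q'/q)b$ coefficientwise to $a'$ and $b'$. For a Ring-LWE pair, with probability $1-o(1)$,
\begin{equation}\label{eq:lwe}
b'\equiv a'z+e'\pmod{q'}
\end{equation}
where all coefficients of $z$ and $e'$ are at most $m^4$ in absolute value. For a uniform pair, the coefficients of $b'$ are independent, and each takes a given value with probability $O(1/q')$.

For each prime $p\mid q'$, the Sch\"onhage--Strassen algorithm multiplies in $\mathcal R_p$ bilinearly with $O(m\log m\log\log m)$ operations~\cite[Section 8.3]{vzgg}. With $a'$ fixed, it computes $a'z$ by that many gates of the form $v\equiv c_1v_1+c_2v_2\pmod p$. Write each gate, and each coefficient of~\eqref{eq:lwe} modulo $p$, as an equation over $\mathbb Z$ with an unknown quotient. In the intended solution every unknown is at most $m^{O(1)}$. Replace each unknown by a sum $\sum_i2^ix_i$ of $O(\log m)$ new ones.

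Each equation now reads $\sum_jc_jx_j=d$, with $t=O(\log m)$ terms and numbers of $L=O(\log m)$ bits. Let $c_{ji},d_i\in\{-1,0,1\}$ be the signed binary digits of $c_j,d$. Replace the equation by
\[
\textstyle\sum_jc_{ji}x_j+k_{i-1}-2k_i=d_i\qquad(0\le i<L),\qquad k_{-1}=k_{L-1}=0 .
\]
These equations imply the old one. Conversely, a solution of the old one with $|x_j|\le1$ extends with integer carries $|k_i|\le t+1$. So we replace each carry by a sum of $t+1$ new unknowns. Each old equation contributes size $O(\log^2m)$, which gives the size bound and the first claim.

A solution with $\|x\|_\infty\le q^{1/3}$ gives~\eqref{eq:lwe} with coefficients at most $m^{O(1)}q^{1/3}$. For a uniform pair this has probability at most $(m^{O(1)}q^{1/3})^{2m}\cdot O(1/q')^m=o(1)$.
\end{proof}

Given a system $Ax=b$ of size $s$ and an integer $K\ge2$, we build two merge trees, each with its root at height $3K$. Discard zero columns and equations $0=0$. Give the rows and columns distinct \emph{colors} in $\{0,1\}^L$, where $L=O(\log s)$.

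A \emph{tag} of color $c$ is a path descending to height $-(L+2)K$. For each $k$ with $c_k=1$, it has a side edge from height $-kK$ down to $-(k+1)K$. An \emph{$i$-pair} consists of two tags with the color of row $i$ that meet at a height in $[0,K]$. It is \emph{low} if this height is $0$ and \emph{high} if it is $K$.

For each column $j$ and each $t=0,\dots,3K$, both trees contain a \emph{group} $(j,t)$. Its \emph{hub} has height $2K+\max\{0,K-t,t-2K\}$ and is joined to the root; for $t=0$ and $t=3K$ it is the root. From the hub hang one tag with the color of column $j$ and, for each row $i$, exactly $|A_{ij}|$ $i$-pairs. With $\theta(t)=\min\{K,\max\{0,t-K\}\}$, these pairs meet at height $\theta(t)$ if $A_{ij}<0$ and at height $K-\theta(t)$ if $A_{ij}>0$.

Finally, $|b_i|$ further $i$-pairs hang from each root. If $b_i>0$ they are high in $M_1$ and low in $M_2$, and if $b_i<0$ the reverse.

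\begin{lemma}\label{lem:gadget}
For a yes instance, $d_I(M_1,M_2)\le2$. If the system is $(3K+1)$-far, then $d_I(M_1,M_2)\ge K/8$.
\end{lemma}
\begin{proof}
Call a group \emph{late} if $t>K$. Unless $K\le t\le2K$, all its pairs are low or high, and the number of low $i$-pairs is
\begin{equation}\label{eq:low}
\max\{0,-A_{ij}\}+A_{ij}\cdot[\text{the group is late}].
\end{equation}

Let $x$ be a solution with entries in $\{-1,0,1\}$. Match group $(j,t)$ of $M_1$ to group $(j,t+x_j)$ of $M_2$ whenever the latter exists. All remaining pairs and column tags hang from the roots. By~\eqref{eq:low}, $M_1$ has $(Ax-b)_i=0$ more remaining low $i$-pairs than $M_2$. The total numbers of remaining $i$-pairs are equal too, so everything that remains can be matched exactly. Heights of common ancestors change by at most $1$, and Lemma~\ref{lem:rel} applies.

Now let $\alpha,\beta$ be $\eps$-compatible with $\eps<K/8$. No node is within $2\eps$ of a height $-(k+\frac12)K$, for $0\le k\le L$. So $\alpha$ and $\beta$ induce mutually inverse bijections between the points at each such height, and these respect ancestry. A tag has one point at height $-K/2$ and $1+c_k$ points at height $-(k+\frac12)K$. Hence we get a color-preserving bijection $\pi$ of tags that changes meeting heights by at most $\eps$. It takes pairs to pairs.

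Let $\mathcal G$ be the set of groups of $M_1$ with hub at height at most $5K/2$. The tags of such a group are mapped to tags that meet below the root, one of them a column tag. So $\pi$ maps the group onto a group of the same column. The same argument for $\pi^{-1}$ shows that $\pi(\mathcal G)$ contains every group of $M_2$ with $K\le t\le2K$. Thus all pairs outside $\mathcal G$ and $\pi(\mathcal G)$ are low or high, and $\pi$ preserves which.

Count the low $i$-pairs in each tree, using~\eqref{eq:low} formally for every group. The count for $M_2$ exceeds that for $M_1$ by $b_i$. By the previous paragraph, the excess is also $\sum_jA_{ij}x_j$, where $x_j$ is the number of late groups of column $j$ in $\pi(\mathcal G)$ minus the number in $\mathcal G$. So $Ax=b$ and $\|x\|_\infty\le3K+1$.
\end{proof}

\begin{theorem}\label{thm:hard}
Assume the hypothesis. Fix $\eta>0$ and a polynomial-time computable integer function $r=r(n)\ge1$. No randomized polynomial-time algorithm approximates the GH distance between metric trees with $n$ nodes and integer edge lengths in $[1,r]$ within
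\[
\min\Bigl\{n/\log^{3+\eta}n,\ \sqrt{rn/\log^{3+\eta}n}\Bigr\}.
\]
The same holds for the interleaving distance between merge trees.
\end{theorem}
\begin{proof}
Choose $\gamma<1/2$ with $1+1/\gamma<3+\eta/2$. Put $n=\lfloor q^{1/4}\rfloor$ and $w=\log^{3+\eta/2}n$. The system from Lemma~\ref{lem:lwe} has $s\log s\le w$ for large $m$. Let $K=\lfloor c\min\{n/w,\sqrt{rn/w}\}\rfloor$ for a small constant $c$, so that $3K+1\le q^{1/3}$.

The trees have $O(Ks)$ tags. After subdivision into edges of length at most $r$, they have $O(Ks\log s\,(1+K/r))$ nodes, which is at most $n$. Pad them to $n$ nodes with unit edges at the roots; this does not affect Lemma~\ref{lem:gadget}. Each root is the midpoint of a longest path of its finite tree. By Theorem~\ref{thm:afnsw} and Lemma~\ref{lem:center} below, $d_{GH}\le4$ in the first case of Lemma~\ref{lem:gadget} and $d_{GH}\ge K/64$ in the second. For both distances the gap $\Omega(K)$ exceeds the stated ratio. An algorithm with that ratio would therefore solve Ring-LWE in time $q^{O(1)}$.
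\end{proof}

\section{Gromov-Hausdorff and Interleaving Distances}\label{sec:gh}

For a metric tree $T$ and a point $u\in T$, let $T^u$ be the merge tree rooted at $u$ with height $-d(u,\cdot)$.

\begin{theorem}[{\cite[Theorem 4.4]{afnsw}}]\label{thm:afnsw}
The minimum of $d_I(T_1^u,T_2^v)$ over nodes $u$ of $T_1$ and $v$ of $T_2$ lies between $\frac12d_{GH}(T_1,T_2)$ and $14\,d_{GH}(T_1,T_2)$.
\end{theorem}

This transfers algorithms from $d_I$ to $d_{GH}$. To transfer hardness, we need to know a good pair of roots.

\begin{lemma}\label{lem:center}
If $c_k$ is the midpoint of a longest path of $T_k$, then $d_I(T_1^{c_1},T_2^{c_2})\le8\,d_{GH}(T_1,T_2)$.
\end{lemma}
\begin{proof}
Take a correspondence of distortion $\delta$. The largest distance from a point $x\in T_k$ is $d(x,c_k)+\frac12\operatorname{diam}T_k$. It differs by at most $\delta$ for related points, and so do the diameters. Hence related points have heights within $3\delta/2$. Since $2f(x\vee x')=f(x)+f(x')+d(x,x')$, Lemma~\ref{lem:rel} applies with $\eta=2\delta$.
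\end{proof}

\section{Computing the Interleaving Distance}\label{sec:alg}

Let $K$ be a large integer and $c>0$ a small constant, and put
\[
w=\Bigl\lfloor \frac{c\log^3K}{(\log\log K)^2}\Bigr\rfloor,\qquad \rho=w^4,\qquad R=K^{1/4},\qquad G=K^{1/10}.
\]
Note that $w\ge\log K$ and $w^{O(1)}=K^{o(1)}$. Hidden constants do not depend on $c$ until the last part of the section.

We describe a decision procedure for two merge trees with at most $wK$ leaves in total. It answers yes if $d_I\le1/2$, and it answers yes only if $d_I=O(K)$.

The procedure cuts both trees at heights about $2K$ apart. An interleaving induces an isomorphism of the cut trees, except that near a cut it may transfer small subtrees from one parent to another. We count these transfers by linear systems of rank $O(w)$. An interleaving yields solutions with entries in $\{-1,0,1\}$. Conversely, integer solutions of norm at most $G$ will yield an $O(K)$-interleaving.

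\paragraph{Short solutions of linear systems.}
The first lemma adapts the block reduction of Schnorr~\cite{schnorr}. It uses an observation familiar from cryptanalysis~\cite{mr}: a small determinant limits the dimension that matters.

\begin{lemma}\label{lem:lattice}
Let $A$ be an integer matrix of rank $O(w)$, with $N=w^{O(1)}$ columns and entries of absolute value $w^{O(1)}$. If $Ay=b$ has a solution in $\{-1,0,1\}^N$, then an integer solution with $\|y\|_2\le G$ can be found in time polynomial in $K$ and the input length.
\end{lemma}
\begin{proof}
Using the Hermite normal form~\cite{kb}, compute an integer solution and a basis $b_1,b_2,\dots$ of the integer kernel in echelon form. Each prefix of this basis generates the integer kernel of a set of columns. The determinant of an integer kernel is at most the product of the norms of a maximal independent set of rows. So every prefix has determinant at most $2^D$, where $D=O(w\log w)$. Every prefix of every basis has determinant at least $1$.

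Let $b_i^*$ be the Gram--Schmidt vectors and $\ell_i=\log\|b_i^*\|$. Split the indices into blocks of length $k=\lfloor\frac1{100}\log K\rfloor$, with possibly a shorter block at the end. Let $v_j$ be the average of $\ell_i$ over block $j$. Alternate two steps until neither applies.
\begin{itemize}
\item LLL-reduce the basis~\cite{lll}. This increases no prefix determinant.
\item Korkine--Zolotarev reduce the projection of two consecutive full blocks, provided this at least halves the determinant of the prefix that ends between them.
\end{itemize}
The second step takes time $2^{O(k)}$ times a polynomial~\cite{mv}. Prefix determinants at block boundaries never increase, so it occurs at most $ND$ times.

In a Korkine--Zolotarev basis of rank $2k$, the product of the first $k$ Gram--Schmidt norms is at most $(2k)^k$ times the product of the last $k$~\cite{schnorr}. So at the end
\[
v_{j+1}\ge v_j-\log(8k)\quad\text{for full blocks},\qquad \ell_{i+1}\ge\ell_i-\tfrac12 .
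\]
Let $t$ be the last index with $\|b_t^*\|\le2\sqrt N$, or $0$ if there is none. We claim that $\ell_i<8k$ for all $i\le t$. Suppose not. Then the block after that of $i$ has average at least $7k$. Since $\ell_t\le k$, the block before that of $t$ has average at most $2k$. Between them, at least $3k/\log(8k)$ consecutive blocks have average at least $4k$. The product of their Gram--Schmidt norms is a ratio of two boundary prefix determinants, so $12k^3/\log(8k)\le D$. This is false if $c$ is small enough.

Reduce the integer solution by the nearest plane method~\cite{babai}. The result $y$ has a component of length at most $\frac12\|b_i^*\|$ along each $b_i^*$. Let $y^*$ be a solution in $\{-1,0,1\}^N$. If the last nonzero coefficient of the lattice vector $y-y^*$ is that of $b_i$, then $\|b_i^*\|\le\frac12\|b_i^*\|+\sqrt N$, and so $i\le t$. Hence $\|y\|_2^2\le N+N2^{16k}\le G^2$.
\end{proof}

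\paragraph{Choosing the cuts.}
Suppress the nodes with one child. Make both trees binary by a perturbation of heights so small that $d_I\le1/2$ becomes $d_I<1$.

Next we trim by some $\theta\le K$. Consider a leaf edge of length at most $R$ in a trimmed tree. Before trimming, the shallower branch at its upper endpoint had depth in $[\theta,\theta+R]$. By averaging over the multiples of $2R$, we can choose $\theta$ so that only $O(wR)$ such edges remain. By (F3) and Lemma~\ref{lem:rel}, it suffices to treat the trimmed trees.

For every integer $i$ such that $2iK$ is within $20K$ of the height of a node, we place a \emph{cut} in $[2iK,(2i+1)K]$. Let $h_1<h_2<\cdots$ be the cuts. The \emph{offset} of a point is the distance from its height to the nearest cut. The \emph{minor branch} at a branch point is the one with fewer leaves, with ties broken arbitrarily. A leaf is \emph{exposed} at $h_j$ if it is within $\rho$ of $h_j$, or if it lies in the minor branch of a branch point within $\rho$ of $h_j$. It is \emph{marginal} at $h_j$ if this holds with $1$ in place of $\rho$.

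\begin{lemma}\label{lem:cuts}
In polynomial time we can choose the cuts so that the following hold.
\begin{itemize}
\item[(P1)] $O(w)$ nodes have offset in $[0,2]\cup[\rho-1,\rho+1]$, and $O(w\rho)$ nodes have offset at most $\rho$.
\item[(P2)] At each cut, $O(w^2)$ leaves are marginal and at most $w^7$ are exposed.
\item[(P3)] If a branch point is within $\rho$ of $h_j$, no node of its minor branch is within $R+1$ of a cut $h_i$ with $i<j$.
\item[(P4)] No leaf edge of length at most $R$ comes within $2R$ of a cut.
\end{itemize}
\end{lemma}
\begin{proof}
Take a prime $P$ of polynomial size that exceeds $K$ and the number of cuts. Choose $a,b$ uniformly modulo $P$, and put the $j$th cut $((a+bj)\bmod P)K/P$ above the start of its interval. The cuts are pairwise independent. The offset of a node falls in a given interval of length $t\ge1$ with probability $O(t/K)$.

The sizes of all minor branches add up to $O(wK\log K)$. So the four counts in (P1) and (P2), summed over all cuts, have expectations $O(w)$, $O(w\rho)$, $O(w\log K)$ and $O(w\rho\log K)$. The expected number of violations of (P3) is $O(wK\log K\cdot\rho R/K^2)=o(1)$. For (P4) it is $O(wR\cdot R/K)=o(1)$. By Markov's inequality some pair $(a,b)$ works, and we try them all.
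\end{proof}

\paragraph{Coarse trees.}
The \emph{coarse tree} $F_k$ has the points of $M_k$ at height $h_j$ as its \emph{vertices of level $j$}, ordered by ancestry. We reserve the word \emph{node} for leaves and branch points of $M_k$. The top level of $F_k$ is a single root.

More generally, a point $p$ with height in $[h_j-\rho,h_j]$ has level $j$. Its \emph{children} $\ch(p)$ are the vertices of level $j-1$ below it. It has two \emph{labels}. The label $\kappa(p)$ is the least distance between the height of a node comparable with $p$ and a cut $h_i$ with $i\le j$, capped at $R$. The label $\kappa^-(p)$ is defined in the same way with $i<j$. Thus
\begin{equation}\label{eq:mono}
\kappa(p)\le\kappa^-(p)\le\kappa(z)\qquad\text{for every }z\in\ch(p).
\end{equation}

A point $p$ is \emph{small} if $\kappa^-(p)=R$ and the coarse subtrees of its children have at most $w^7$ leaves in total. All labels in these subtrees then equal $R$. The \emph{type} of such a subtree is its isomorphism class, levels included. For a set $S$ of their roots, $[S]$ is the vector that counts each type.

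A point at height $h_j$ or $h_j-1$ is \emph{central} if it is comparable with a node within $2$ of $h_j$. Its edge then has an endpoint of offset at most $2$, so there are $O(w)$ central points in all. A \emph{door} is a small central point at a height $h_j-1$.

The \emph{weight} $W(u)$ of a vertex is the number of nodes below it with offset at most $\rho$. By (P1), each level has $O(w)$ vertices of weight at least $\rho/40$. So for each level we can fix a threshold in $[\rho/20,\rho/10]$, common to both trees, at distance $\Omega(w^3)$ from all weights on that level. A vertex is \emph{heavy} if its weight exceeds the threshold.

The roots are \emph{anchors}, and so is every heavy child of an anchor. The other children of an anchor are its \emph{pieces}; we identify a piece with its labeled subtree. The anchors of $F_k$ form a tree with $O(w)$ leaves. We reset both labels of every anchor to $0$, which preserves~\eqref{eq:mono} in $F_1$ and $F_2$.

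\paragraph{Moves.}
We will transform $F_1$ into $F_2$ through other labeled trees on the same levels. Write $a_j$ for the ancestor of a vertex $a$ on level $j$. A level-preserving partial bijection $\varphi$ between the vertices of two such trees is a \emph{$\lambda$-move} if both $\varphi$ and $\varphi^{-1}$ satisfy the following.
\begin{itemize}
\item[(M1)] If $a$ is matched, then $|\kappa^-(a)-\kappa^-(\varphi a)|\le\lambda$, and $|\kappa(a_j)-\kappa((\varphi a)_j)|\le\lambda$ for all $j$ from the level of $a$ upward.
\item[(M2)] If $a$ is unmatched, then $\kappa(a)\le\lambda$ and $\kappa^-(a)\ge R-\lambda$.
\item[(M3)] If $a$ is matched and $j$ is above its level, then $\varphi(a_j)=(\varphi a)_j$, unless $\kappa(a_j)\le\lambda$ and $\kappa(a_{j-1})\ge R-\lambda$. In the latter case we call $a$ \emph{$\lambda$-exempt} at $j$.
\end{itemize}
A $\lambda$-move $\varphi$ followed by a $\lambda'$-move is a $(\lambda+\lambda')$-move. Indeed, by (M1), if $\varphi a$ is $\lambda'$-exempt or satisfies the inequalities of (M2) with $\lambda'$, then $a$ has the same property with $\lambda+\lambda'$. Also, $\lambda$-moves that act on disjoint subtrees hanging from anchors combine into one $\lambda$-move.

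\begin{lemma}\label{lem:move}
If there is a $\lambda$-move from $F_1$ to $F_2$ with $\lambda<R/2$, then $d_I(M_1,M_2)\le16K$.
\end{lemma}
\begin{proof}
By~\eqref{eq:mono}, each vertex is exempt on at most one level, and the parent of an unmatched vertex is matched. So every leaf has a matched vertex at most $8K$ above it.

Suppose matched vertices $a,b$ have a common ancestor on level $i$. On one of the levels $i,i+1,i+2$ neither is exempt. Hence $\varphi a$ and $\varphi b$ have a common ancestor on level $i+2$, if that level exists.

Let $z=\varphi a\vee\varphi b$ in $M_2$. If $z$ is $\varphi a$ or $\varphi b$, then $g(z)\le f(a\vee b)$. Otherwise $z$ is a node. Let $h_i$ be the last cut lower than $g(z)$. By the previous paragraph, $f(a\vee b)>h_{i-2}\ge g(z)-8K$. The argument is symmetric, so Lemma~\ref{lem:rel} applies with $\eta=8K$.
\end{proof}

The next lemma lets us borrow a few subtrees. Its proof is the iteration behind the involution principle of Garsia and Milne~\cite{gm}.

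\begin{lemma}\label{lem:cancel}
Let $F$ and $F'$ have the same anchors. Let $Z$ be a family of subtrees, with $z$ leaves in total, to be hung from these anchors. Suppose a $\lambda$-move $\varphi$ from $F\cup Z$ to $F'\cup Z$ fixes every anchor. Then there is a $(z+1)\lambda$-move from $F$ to $F'$.
\end{lemma}
\begin{proof}
For $a\in F$, apply $\varphi$ repeatedly until the image leaves $Z$, and match $a$ to that image. If an unmatched vertex is reached first, leave $a$ unmatched. This defines a partial bijection, whose inverse arises in the same way from $\varphi^{-1}$. Each level of $Z$ has at most $z$ vertices, so a trajectory has at most $z+1$ steps. This gives (M1) and (M2).

Suppose $a$ is matched and not $(z+1)\lambda$-exempt at $j$. Then no vertex of its trajectory is $\lambda$-exempt at $j$. So $\varphi$ maps the level-$j$ ancestor of each of these vertices to that of the next. If $a_j$ is an anchor, these ancestors all equal $a_j$. Otherwise none of them is an anchor, and each lies in $Z$ exactly when the corresponding vertex does. In both cases $a_j$ is matched to the level-$j$ ancestor of the image of $a$.
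\end{proof}

\paragraph{Links between pieces.}
A \emph{float} is an auxiliary vertex that hangs from an anchor, has labels $\kappa=0$ and $\kappa^-=R$, and has a single child. The subtree of that child has all labels $R$, and its type is the type of the float.

Let $u$ be a piece of level $j$ and let $t\in\{0,\dots,\rho\}$. A \emph{$t$-core} of $u$ is a point $m$ below $u$ at height $h_j-t$ such that all other points below $u$ at that height are small. Let $S(u,m)$ be the set of children of $u$ that are not below $m$. Let $F_t(m)$ be the labeled tree formed by the points below $m$ at the heights $h_i-t$. At most $W(u)+1$ points below $u$ have height $h_j-t$, so the subtrees in $S(u,m)$ have $w^{O(1)}$ leaves.

Let $u\in F_1$ and $v\in F_2$ be pieces of level $j$ with $t$-cores $m$ and $m'$. Suppose some isomorphism from $F_t(m)$ to $F_t(m')$ changes each label by at most $1$. This can be tested bottom-up by bipartite matching. We call $[S(u,m)]-[S(v,m')]$ the \emph{surplus}, and we keep $(u,v,m,m')$ as a \emph{link} in two cases:
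\begin{itemize}
\item the surplus is zero (a \emph{plain} link);
\item the surplus is nonzero, $u$ and $v$ are central, and the surplus lies in the span of the vectors $[\ch(d)]$, over the doors $d$ of level $j$ below $u$ or $v$ (a \emph{special} link).
\end{itemize}
A piece is \emph{removable} if it is small and central, or if it is a child of a door. It is \emph{marked} if it is removable or is an end of a special link. There are $w^{O(1)}$ special links and marked pieces.

\begin{lemma}\label{lem:elementary}
Each of the following changes, and its reverse, is a $(2\rho+1)$-move that fixes the anchors. It may be applied to a copy of the piece hanging from any anchor $p$ of the appropriate level.
\begin{itemize}
\item[(i)] For a link, replace $u$ by $v$, add floats for $S(u,m)$ at $p$, and then remove floats for $S(v,m')$. A plain link needs no floats beforehand and leaves none.
\item[(ii)] \emph{Dissolve} a small central piece $u$: replace it by floats for $\ch(u)$ at $p$.
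\item[(iii)] Replace a piece that is a child of a door by a float at the parent of $p$.
\end{itemize}
\end{lemma}
\begin{proof}
In (ii) and (iii), match the transferred subtrees to themselves. Their labels are $R$, and their old and new parents have $\kappa\le2$. So (M1)--(M3) hold.

For (i), it suffices to show that replacing $u$ by $F_t(m)$ and floats for $S(u,m)$ is a $\rho$-move. We then apply the isomorphism and the reverse replacement for $v$.

Match $u$ to $m$, and match the subtrees in $S(u,m)$ to their copies. From each other vertex $a$, of level $i$ say, descend to height $h_i-t$ while avoiding minor branches, and match $a$ to the point reached. If the descent ends early at a leaf, then by (P4) the vertex $a$ lies on that leaf edge. It has $\kappa\le t$ and $\kappa^-=R$, and we leave it unmatched. An unmatched point of $F_t(m)$ lies in the minor branch of a branch point within $t$ of its cut. So it has $\kappa\le t$, and $\kappa^-=R$ by (P3). This gives (M2).

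Matched points have equal $\kappa^-$, by (P3) and the definition of a core. Consider a point at height $h_i-t$ and its ancestor at height $h_i$. If the path between them contains no node, they have equal $\kappa$; otherwise both have $\kappa\le t$. If $S(u,m)\ne\emptyset$, then $\kappa(u)\le t$. This gives (M1).

Finally, the equality in (M3) can fail on level $i$ only for a vertex whose ancestor in $M_k$ at height $h_i-t$ is an unmatched point of $F_t(m)$, or a point of level $j$ other than $m$. That point has $\kappa^-=R$ and has a branch point at most $t$ above it. So the vertex and its image are both $t$-exempt at $i$.
\end{proof}

\paragraph{Decision procedure.}
Working upward, call two anchors $p\in F_1$ and $q\in F_2$ of the same level \emph{compatible} if
\begin{itemize}
\item their anchor children have a perfect matching by compatible pairs, and
\item their pieces have a matching by links that leaves only removable pieces unmatched.
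\end{itemize}
Both conditions are bipartite matching problems. If the roots are not compatible, answer no.

Two anchors are \emph{related} if they are compatible and so are their ancestors on every higher level. The connected components of this relation are the \emph{classes}. Each class has $O(w)$ members. The parents of the members of a class $P$ lie in one class $P^+$. Every member of $P^+$ has a child in $P$, because this property passes along related pairs. Let $\mathcal D(P)$ consist of $P$ and all its descendant classes.

The pieces of $P$ are the pieces of its members. Their connected components under the plain links between them are the \emph{kinds} of $P$. Give $P$ one coordinate for each kind and one for each type of float. Let $e_u$ be the unit vector of the kind of $u$, and let $[S]_P$ be $[S]$ written in the float coordinates of $P$. For an anchor $p$, let $\nu(p)$ be the sum of $e_u$ over its pieces. The \emph{operations} of $P$, and their vectors, are
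\[
\begin{array}{ll}
\text{a special link between pieces of }P: & e_v-e_u+[S(u,m)]_P-[S(v,m')]_P,\\[2pt]
\text{the dissolution of a small central piece $u$ of }P: & -e_u+[\ch(u)]_P,\\[2pt]
\text{a door $d$ below a member of $P$, on its level}: & -\sum_{z\in\ch(d)}e_z+[\ch(d)]_{P^+}.
\end{array}
\]
The class of the roots has no doors. Over all classes there are $w^{O(1)}$ operations, and their entries are $w^{O(1)}$. Their vectors have rank $O(w)$. Indeed, only $O(w)$ operations are not links, and the links lie in the span of one vector for each central piece and one for each door.

For related anchors $p,q$ in class $P$, the system $\Sigma(p,q)$ has an integer unknown $y_o$ for each operation $o$ of a class in $\mathcal D(P)$. It requires
\[
\sum_o y_o\cdot(\text{vector of }o)\;=\sum_{\text{anchors }q'\text{ below }q}\nu(q')\;-\sum_{\text{anchors }p'\text{ below }p}\nu(p')
\]
in all coordinates of the classes in $\mathcal D(P)$. The coordinates of $P^+$ are left free.

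Working upward again, \emph{accept} a related pair $(p,q)$ if its anchor children have a perfect matching by accepted pairs and the algorithm of Lemma~\ref{lem:lattice} returns a solution of $\Sigma(p,q)$ of norm at most $G$. Store this solution. Answer yes if the pair of roots is accepted. The coarse trees have polynomial size, so the procedure runs in polynomial time.

\begin{lemma}\label{lem:complete}
If $d_I(M_1,M_2)<1$, the procedure answers yes.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:bij}, and delete every point that has no leaf of $X_1$ or $X_2$ below it. Each deleted branch has depth at most $4$. By (P4), it and its point of attachment have offset more than $R+1$. So the coarse trees, labels and weights do not change.

Identify $X_1$ with $X_2$, and regard each point as the set of leaves below it. Call a leaf marginal or exposed if it is so in either tree. The nodes above a leaf $x$ have the heights $f(x\vee x')$ in $M_1$ and $g(x\vee x')$ in $M_2$. This has two consequences. First, points of the same level with the same leaf set have labels within $1$, apart from the resetting at anchors. Second, by (P3), a point of level $j$ whose leaves are all exposed at $h_j$ is small. Each of its children is then also a vertex of the other coarse tree, with the same type.

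\smallskip\emph{Partners.}
Leaves that are not marginal at $h_j$ are partitioned in the same way by the level-$j$ vertices of $F_1$ and of $F_2$. Call $u\in F_1$ and $v\in F_2$ of level $j$ \emph{partners} if they share such a leaf. This is a matching, and partners differ in only $O(w^2)$ leaves. A vertex without a partner consists of marginal leaves, so it is small and central.

Let $u,v$ be partners. A point $d$ below $u$ at height $h_j-1$ is contained in $v$ or is disjoint from $v$. In the latter case call $d$ \emph{departing}; its leaves are then marginal. For $x\in u\cap v$ and $x'\in d$, the node $x\vee x'$ is within $1$ of $h_j$ in both trees. So $d$ is a door, and $u$ and $v$ are central. Let $\out(u)$ be the set of children of the departing points below $u$. If $u$ has no partner, let $\out(u)=\ch(u)$. Define the same for vertices of $F_2$.

\smallskip\emph{Anchors.}
A heavy vertex $u$ has more than $O(w^2)$ leaves, so it has a partner $v$. Consider the subtrees spanned by $u\cap v$ in the two trees. Each omits only $O(w^2)$ nodes below $u$ or $v$. Their sorted lists of leaf heights differ entrywise by at most $1$, and so do their sorted lists of branching heights. By (P1), $|W(u)-W(v)|=O(w^2)$, so $v$ is heavy too.

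If a leaf of $u\cap v$ were marginal at $h_{j+1}$, then (P3) would give $u$ or $v$ weight zero. Hence the parents of $u$ and $v$ are partners. By induction from the roots, partnership is an isomorphism between the two trees of anchors.

\smallskip\emph{Pieces.}
We claim that partner pieces $u,v$ of level $j$ have a link with surplus $[\out(u)]-[\out(v)]$. Since $W(u)\le\rho/10$, there is an integer $t\in[2,\rho-1]$ such that no node below $u$ is within $1$ of any height $h_i-t$. Choose $x\in u\cap v$, not exposed at $h_j$ if possible. If $f(x)>h_j-t$, then $u=v=\{x\}$ by (P4), and the $0$-cores $u$ and $v$ give a plain link.

Otherwise let $m,m'$ be the ancestors of $x$ at height $h_j-t$ in the two trees. By the choice of $t$, the trees $F_t(m)$ and $F_t(m')$ consist of the same leaf sets, so their labels are within $1$. Every other point below $u$ or $v$ at height $h_j-t$ has only exposed leaves. If $x$ is not exposed, this is because such a point lies in the minor branch where it meets $x$. If $x$ is exposed, then all leaves of $u$ and $v$ are. Thus $m$ and $m'$ are cores. The children that belong to both $S(u,m)$ and $S(v,m')$ cancel, leaving the surplus $[\out(u)]-[\out(v)]$. If this is nonzero, there is a departing point, and the conditions for a special link hold.

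\smallskip\emph{The equations.}
Let $p,q$ be partner anchors of level $j+1$. Each piece of $p$ lies in $\out(p)$, or has no partner, or has a partner that is a piece of $q$ outside $\out(q)$. The same holds for $q$. Pieces of the first two sorts are removable. So all partner anchors are compatible, and hence related.

For each such pair, take with coefficient $1$ the departing doors of $p$, the dissolutions of its pieces of the second sort, and the special links found above for the third sort. Take with coefficient $-1$ the corresponding doors and dissolutions for $q$. In the kind coordinates these operations add up to $\nu(q)-\nu(p)$.

Now consider the float coordinates of the class of $p$. These operations, together with the doors chosen for the anchor children, contribute
\[
\sum_{u\in\ch(p)\setminus\out(p)}[\out(u)]\;-\sum_{v\in\ch(q)\setminus\out(q)}[\out(v)].
\]
A vertex $z\in\out(u)$ in the first sum has only leaves marginal at $h_j$. So it is also a vertex of $F_2$, with the same type. Its parent $v$ there meets $p\cap q$, so $v\in\ch(q)\setminus\out(q)$. As $v$ is not the partner of $u$, we have $z\in\out(v)$. By symmetry the two sums are equal.

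Adding up over the partner anchors below $p$ and $q$ gives a solution of $\Sigma(p,q)$. No operation is used twice, so its entries lie in $\{-1,0,1\}$. By Lemma~\ref{lem:lattice} and induction, all partner anchors are accepted.
\end{proof}

\begin{lemma}\label{lem:sound}
If the procedure answers yes, then $d_I(M_1,M_2)\le16K$.
\end{lemma}
\begin{proof}
We construct a $\lambda$-move from $F_1$ to $F_2$ with $\lambda<R/2$ and apply Lemma~\ref{lem:move}.

\smallskip\emph{Distributing the solution.}
We go down from the root. Each anchor $p\in F_1$ receives an accepted pair $(p,\bar p)$ and a solution $y$ of $\Sigma(p,\bar p)$; the root receives its stored solution. Let $y^p$ be the restriction of $y$ to the operations of the class of $p$.

Match the anchor children of $p$ and $\bar p$ by accepted pairs. In each child class $P'$, select one of these pairs. Give every unselected pair its stored solution. Give the selected pair the restriction of $y$ to $\mathcal D(P')$, minus the solutions of the other pairs in $P'$. By linearity, this solves the system of the selected pair.

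The tree of anchors has $O(w)$ leaves, so there are $O(w)$ unselected pairs in all, and $\|y^p\|_2=O(wG)$. For every $p$:
\begin{itemize}
\item[(a)] in the kind coordinates, the operations of $y^p$ add up to $\nu(\bar p)-\nu(p)$;
\item[(b)] in the float coordinates of the class of $p$, the operations of $y^p$ and the doors of $y^{p'}$, over the anchor children $p'$ of $p$, add up to zero.
\end{itemize}

Identify $p$ with $\bar p$, and call the multiset of copies of pieces that currently hang from it its \emph{pool}. As a first move, apply at every $p$ the plain links of the matching that makes $p$ and $\bar p$ compatible. The pool becomes $\mu+X$, while the pieces of $\bar p$ form $\mu+Y$. Here $X$ and $Y$ consist of marked pieces, and $\mu$ contains all unmarked pieces of $\bar p$. Only $w^{O(1)}$ anchors lie in classes that have operations, and at all others $X=Y=\emptyset$. We treat the former one at a time. Let $p$ be one of them, in class $P$.

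\smallskip\emph{Transport within a kind.}
Suppose the pool contains a copy of $u$ and, in addition, all unmarked pieces of $\bar p$ with at most one exception. Let $u'$ be of the same kind as $u$. We claim that a $w^{O(1)}$-move replaces $u$ by $u'$ and leaves the rest of the pool as it was.

From any piece of $P$, follow the compatibility matchings along a path of related anchors to $\bar p$. Within $|P|$ plain links we reach a piece of $\bar p$ or a marked piece. Replace each piece on a plain path from $u$ to $u'$ by the piece so reached, and remove loops. Then drop the marked pieces and the exceptional one; there are only $w^{O(1)}$ of these. We obtain a sequence $u=u_0,u_1,\dots,u_k=u'$ whose inner terms are distinct pieces present in the pool. Consecutive terms are $w^{O(1)}$ plain links apart. Turning each $u_i$ into $u_{i+1}$ simultaneously proves the claim, however large $k$ is.

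\smallskip\emph{Carrying out the operations.}
Form a multigraph on the kinds of $P$ and one extra vertex $*$. It has an arc for each special link. It has an arc from the kind of $u$ to $*$ for each dissolution of $u$, and one from the kind of $z$ to $*$ for each child $z$ of each door of $P$.

Suppose for now that floats are available whenever needed. A piece can then traverse an arc in either direction: transport it to the right piece of its kind and apply Lemma~\ref{lem:elementary}. A piece disappears on arriving at $*$, and a new one is created on leaving $*$.

By (a), $y^p$ defines an integer flow whose net outflow at each kind is the number of its pieces in $X$ minus the number in $Y$. Decompose this flow into cycles and paths. The paths start at elements of $X$ or at $*$, and end at elements of $Y$ or at $*$. Each element of $X$ and of $Y$ is used exactly once, and paths of length zero are allowed.

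Every component of the multigraph contains $*$ or the kind of a piece of $p$. To see this, follow the compatibility matchings to $p$, now using special links as well; the process stops early only at a removable piece. The pool still has the same kinds as the original pieces of $p$.

We perform the cycles first. For each, take a piece from the pool or from $*$ in the right component. Lead it to the cycle by a shortest path, around the cycle, and back along the same path, and restore it to its original form. The two trips along the path have opposite effects on the floats. Then lead the elements of $X$, and new pieces from $*$, along their paths, and finish by transporting them to the elements of $Y$. At most one piece of $\mu$ is away at any time, so transport is always possible. The pool ends as $\mu+Y$.

\smallskip\emph{Removing the floats.}
Over all anchors there are $w^{O(1)}G$ traversals. Each is a $w^{O(1)}$-move and uses floats with $w^{O(1)}$ leaves. So a family $Z$ of floats with $w^{O(1)}G$ leaves, supplied at the start, suffices. By (b), every anchor ends with the same floats as it began with. We thus have a $w^{O(1)}G$-move from $F_1\cup Z$ to $F_2\cup Z$ that fixes the anchors. Lemma~\ref{lem:cancel} gives a $\lambda$-move from $F_1$ to $F_2$ with
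\[
\lambda=w^{O(1)}G^2=K^{1/5+o(1)}<R/2. \qedhere
\]
\end{proof}

\paragraph{Putting it together.}
Recall that $w_n=\log^3n/(\log\log n)^2$.

\begin{theorem}\label{thm:main}
The interleaving distance between two merge trees with $n$ nodes in total can be approximated within $O(\min\{n/w_n,\sqrt{rn/w_n}\})$ in deterministic polynomial time. Here $r$ is the ratio of the largest to the smallest length of a finite edge.
\end{theorem}
\begin{proof}
Whether $d_I=0$ is a question of tree isomorphism. Otherwise we test every positive candidate $\eps$ from (F1), after scaling heights so that $\eps=1/2$. Each test will succeed if $d_I\le\eps$, and only if $d_I=O(K\eps)$. The least successful candidate then determines $d_I$ within a factor of $O(K)$.

For the first bound, take $K=Cn/w_n$ with a large constant $C$. Then $n\le wK$, and Lemmas~\ref{lem:complete} and~\ref{lem:sound} provide the test.

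For the second bound we may assume $r\le n$. Take $K=C\sqrt{rn/w_n}$, so that $\log K=\Theta(\log n)$. If all edges are longer than $1$, use (F2). Otherwise the finite edges have total length at most $rn$. Trim both trees by $K$. Below the leaves of the trimmed trees lie disjoint paths of length $K$ in the original trees. So at most $rn/K+2\le wK$ leaves remain, and the decision procedure applies. By (F3) and Lemma~\ref{lem:rel}, it is again a valid test.
\end{proof}

Running this algorithm for every pair of roots in Theorem~\ref{thm:afnsw} gives the following.

\begin{corollary}\label{cor:main}
The GH distance between two metric trees with $n$ nodes in total can be approximated in deterministic polynomial time within
\[
O\left(\min\left\{\frac{n(\log\log n)^2}{\log^3n},\ \frac{\sqrt{rn}\,\log\log n}{\log^{3/2}n}\right\}\right),
\]
where $r$ is the ratio of the largest to the smallest edge length.
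\end{corollary}

\section{Conclusion}

Under the Ring-LWE hypothesis, Theorem~\ref{thm:hard} and Corollary~\ref{cor:main} determine the best polynomial-time ratio for metric trees up to a factor of $\log^{o(1)}n$, for every $r$. We have not removed this last factor. Our algorithm uses lattice reduction only through Lemma~\ref{lem:lattice}, and the lower bound indicates that a further power of $\log n$ would require new lattice algorithms. We also leave open the largest ratio that is NP-hard to achieve.

\end{document}
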